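\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\Zs}{\mathcal Z}
\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$ {\bf #1.}}

\title{Hydrodynamic limit of the XXZ chain without bound states}
\author{Claude}
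\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we derive generalized hydrodynamics from the Schr\"odinger
dynamics of the XXZ spin chain, for states made of unbound magnons at positive
density. The anisotropy is arbitrary and includes the Heisenberg point. The
momenta range over any proper closed arc on which the magnon energy does not
vanish. We show that, if the local conserved densities of such states converge
at time zero, then they converge at all times on the Euler scale to the unique
solution of the hydrodynamic equation. No local equilibrium or ergodicity
assumption is made, and every admissible initial profile is attained, including
those of zero temperature. The proof rests on a superexponential stationary
phase estimate for the Bethe transform, and on an exclusion argument which
removes the spurious stationary points. States containing bound magnons are not
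covered.
\end{abstract}

\section{Introduction}

Passing from reversible microscopic dynamics to the equations of fluids is one
of the oldest problems of mathematical physics. For generic interactions the
known derivations of the Euler equations need either a small noise \cite{OVY}
or an unproved ergodic hypothesis \cite{NY}. Integrable systems have infinitely
many conservation laws, and are expected to obey a different macroscopic theory.
This theory, \emph{generalized hydrodynamics}, was proposed in \cite{BCDF} for
the XXZ spin chain and in \cite{CDY} for integrable field theories, and it has
since been tested in cold atom experiments \cite{SBDD}.

We consider here the XXZ chain on $\Z$,
\begin{equation}\label{eq:H}
H=-\sum_{x\in\Z}\Big(S^1_xS^1_{x+1}+S^2_xS^2_{x+1}
+\Delta\big(S^3_xS^3_{x+1}-\tfrac14\big)\Big),\qquad \Delta\in\R,
\end{equation}
on configurations with finitely many down spins, called \emph{magnons}. A magnon
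of momentum $k$ has energy $E(k)=\Delta-\cos k$. When it crosses a magnon of
momentum $k'$ it keeps its momentum and is displaced by an amount
\begin{equation}\label{eq:phi}
\varphi(k,k')=\frac{\Delta(\cos k'-\Delta)}{|w(k,k')|^2},\qquad
w(k,k')=\cos\frac{k+k'}2-\Delta e^{i(k-k')/2}.
\end{equation}
Take a number of magnons of order $L$, spread over a length of order $L$, and
wait for a time of order $L$. Each binary interaction is then negligible on the
macroscopic scale, but their cumulative effect is not. The prediction of
\cite{BCDF} is that, in the absence of bound states, the density $f(t,x,k)$ of
magnons solves
\begin{equation}\label{eq:ghd}
\pa_tf+\pa_x(vf)=0,\qquad
v(k)=E'(k)+\int\varphi(k,k')f(k')\big(v(k')-v(k)\big)\,dk'.
\end{equation}
The usual argument for \eqref{eq:ghd} postulates local relaxation and then
inserts the value of the currents in eigenstates \cite{BPP}.

Proofs are available for some classical systems: hard rods \cite{BDS}, the
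box-ball system \cite{CS}, and very recently the Toda lattice at small density
\cite{AN}. On the quantum side, an exact transport equation has been found for
the rational Calogero model \cite{BE}, where the velocities are not modified by
the interaction. The work closest to ours is that of Doyon and H\"ubner
\cite{DH} on the Lieb--Liniger gas. By a formal stationary phase analysis of the
Bethe wave function they obtain a classical scattering relation, and they show
by convexity that it has a unique solution. They state that their derivation is
incomplete, and single out the sum over permutations as an obstacle. To the best
of our knowledge, no hydrodynamic limit has been proved for \eqref{eq:H} with
$\Delta\ne0$.

In this paper we prove \eqref{eq:ghd}, for all $\Delta$ and all times, on
invariant subspaces of unbound magnons (Theorem \ref{thm:main}). Besides the sum
over permutations, the spin chain presents a second difficulty. In the
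antiferromagnetic regime the displacement \eqref{eq:phi} has the opposite sign
to that of the Bose gas, so the convexity used in \cite{DH} is lost. We replace
it by the Pauli principle for the Bethe quasi-particles.

We stress what is not proved. The conjecture of \cite{BCDF} also involves bound
states of magnons, the so-called strings, and we do not treat them. In
particular our result does not apply to thermal Gibbs states. It applies to
states of positive entropy built from unbound magnons, and to states whose
conserved densities are those of local ground states.

In Section \ref{sec:pde} we solve \eqref{eq:ghd} and establish the positivity
lemma on which the exclusion argument is based. In Section \ref{sec:scatt} we
derive the scattering relation, first formally and then rigorously. In Section
\ref{sec:limit} we pass from the positions of the magnons to all local conserved
densities and prove the main theorem. Section \ref{sec:ex} is devoted to the
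zero temperature case.

\section{Existence of hydrodynamic solutions}\label{sec:pde}

\subsection{The scattering shift}

Rotating every second spin by $\pi$ about the third axis turns $H$ into minus
the Hamiltonian with anisotropy $-\Delta$, and shifts the momenta by $\pi$. We
allow times of both signs. Hence there is no loss in considering only arcs on
which $E<0$.

\begin{defn}\label{def:I}
Throughout the paper $I$ is a compact interval of length less than $2\pi$ on
which $\cos k>\Delta$. We fix an interval $I'$ with the same properties which
contains $I$ in its interior. For $g\in L^1(I)$ we set
\[
(\varphi g)(k)=\int_I\varphi(k,k')g(k')\,dk',\qquad \sigma_g=1+\varphi g .
\]
\end{defn}

With this normalization $\Delta<1$, the kernel $\varphi$ has the sign of
$\Delta$, and $\Delta=-1$ is the Heisenberg antiferromagnet. The function $w$
does not vanish on $I'\times I'$. It is positive on the diagonal and satisfies
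$w(k',k)=\overline{w(k,k')}$. Therefore $w=|w|e^{-i\theta/2}$ with $\theta$ real
analytic and antisymmetric, and differentiation gives
$\pa_k\theta(k,k')=\varphi(k,k')$.

We also use the standard rapidity parametrization \cite{Tak}. For $n=1,2$ let
\begin{center}
\renewcommand{\arraystretch}{2.1}
\begin{tabular}{c|c|c|c}
$\Delta$ & range of $\lambda$ & $a_n(\lambda)$ & Fourier transform $\hat a_n(\xi)$\\ \hline
$-\cos\gamma$, $0<\gamma<\pi$ & $\R$ &
$\dfrac1\pi\dfrac{\sin n\gamma}{\cosh2\lambda-\cos n\gamma}$ &
$\dfrac{\sinh((\pi-n\gamma)\xi/2)}{\sinh(\pi\xi/2)}$\\
$-1$ & $\R$ & $\dfrac1\pi\dfrac{n/2}{\lambda^2+n^2/4}$ & $e^{-n|\xi|/2}$\\
$-\cosh\eta$, $\eta>0$ & $\R/\pi\Z$ &
$\dfrac1\pi\dfrac{\sinh n\eta}{\cosh n\eta-\cos2\lambda}$ &
$e^{-n\eta|\xi|/2}$, $\xi\in2\Z$
\end{tabular}
\end{center}
The map $k(\lambda)=2\pi\int_0^\lambda a_1$ parametrizes the set
$\{\cos k>\Delta\}$ modulo $2\pi$. The energy $E(k(\lambda))$ is a nonzero
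constant multiple of $a_1(\lambda)$, and
\begin{equation}\label{eq:rap}
\varphi(k(\lambda),k(\lambda'))\,a_1(\lambda)=-a_2(\lambda-\lambda').
\end{equation}

\begin{lem}\label{lem:kappa}
We have $\kappa:=\sup_{k'\in I}\frac1{2\pi}\int_I|\varphi(k,k')|\,dk<1$.
\end{lem}

\begin{proof}
We may assume $\Delta\ne0$. With $\zeta=e^{ik}$ and $\zeta'=e^{ik'}$,
\[
e^{i\theta(k,k')}=\frac{1+\zeta\zeta'-2\Delta\zeta'}{1+\zeta\zeta'-2\Delta\zeta}.
\]
This is a M\"obius function of $\zeta$ with determinant
$4\Delta\zeta'(\cos k'-\Delta)\ne0$, and it preserves the unit circle. So
$|\varphi(\cdot,k')|$ is positive and has integral $2\pi$ over a period. Since
$I$ is compact and shorter than a period, the claim follows.
\end{proof}

The quantity $\sigma_g/2\pi$ is the density of available states. The next lemma
says that an exclusion bound involving only $|\sigma_g|$ already forces
$\sigma_g$ to be positive. The positivity of the kernels $s$ and $R$ in its
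proof is classical, see \cite{YY,DGK}. We write $u_-=\max(-u,0)$.

\begin{lem}\label{lem:pos}
There is $c>0$, depending on $\Delta$ and $I$, with the following property. If
$g\in L^1(I)$ satisfies
\begin{equation}\label{eq:weakpauli}
-(\sigma_g)_-\le2\pi g\le|\sigma_g|\qquad\text{a.e. on }I,
\end{equation}
then $\sigma_g\ge c$ and $0\le2\pi g\le\sigma_g$ on $I$.
\end{lem}

\begin{proof}
It suffices to prove $\sigma_g\ge c$.

\step{The case $\Delta\ge0$} Here $\varphi\ge0$, so
$\sigma_g\ge1-\frac1{2\pi}\varphi(\sigma_g)_-$. Lemma \ref{lem:kappa} gives
$\|(\sigma_g)_-\|_{L^1}\le\kappa\|(\sigma_g)_-\|_{L^1}$. Thus $(\sigma_g)_-=0$
and $\sigma_g\ge1$.

\step{The case $\Delta<0$} Let $G(\lambda)=2\pi a_1(\lambda)g(k(\lambda))$ if
$k(\lambda)\in I$, and $G=0$ otherwise. Let $U=a_1-a_2*G$. By \eqref{eq:rap},
$U=a_1\sigma_g$ on the preimage of $I$. Hence $G\le|U|$ almost everywhere, that
is, $U-G\ge-2U_-$. Moreover $U+a_2*U=a_1+a_2*(U-G)$, so that
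\begin{equation}\label{eq:holes}
U=s+R*(U-G),\qquad \hat s=\frac{\hat a_1}{1+\hat a_2},\qquad
\hat R=\hat s\,\frac{\hat a_2}{\hat a_1}.
\end{equation}
In the three cases of the table, $\hat s(\xi)=1/(2\cosh(\beta\xi/2))$ with
$\beta=\gamma,1,\eta$ respectively. So $s$ is a hyperbolic secant or a
periodized one. It is strictly positive and has integral $1/2$.

The quotient $\hat a_2/\hat a_1$ is the transform of a nonnegative function of
integral at most one. Indeed, in the last two cases it equals $\hat a_1$. In the
first case $\gamma<\pi/2$, and the quotient is
$\sinh((\pi-2\gamma)\xi/2)/\sinh((\pi-\gamma)\xi/2)$, a rescaled copy of
$\hat a_1$ with a different $\gamma$. We conclude that $R\ge0$ and
$\int R\le1/2$.

The function $U$ is continuous, and it vanishes at infinity when
$\lambda\in\R$. If $U_-\not\equiv0$, then at a maximum point $\lambda_*$ of
$U_-$ the identity \eqref{eq:holes} gives
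\[
-\max U_-=U(\lambda_*)\ge s(\lambda_*)-\max U_-,
\]
which is impossible. So $U\ge0$. Then $U-G\ge0$, and \eqref{eq:holes} yields
$U\ge s$. Thus $\sigma_g\ge s/a_1$, which is bounded below on $I$.
\end{proof}

\subsection{Global solutions}

We now give the notion of solution of \eqref{eq:ghd}.

\begin{defn}\label{def:sol}
A function $f\in L^1(\R\times I)$ is an \emph{admissible profile} if
$0\le2\pi f(x,\cdot)\le\sigma_{f(x,\cdot)}$ for a.e.\ $x$. A \emph{solution} of
\eqref{eq:ghd} is a family of admissible profiles $f(t)$, $t\in\R$, such that
the function $M(t,x,k)=\int_{-\infty}^xf(t,x',k)\,dx'$ has the following
properties.
\begin{itemize}
\item[(i)] $M$ is Lipschitz in $(t,x)$, uniformly in $k$, and $M(t,\infty,k)$
does not depend on $t$.
\item[(ii)] The current $j=-\pa_tM$ satisfies $\sigma_f\,j=f\,(E'+\varphi j)$
almost everywhere.
\end{itemize}
\end{defn}

With $v=(E'+\varphi j)/\sigma_f$, condition (ii) is exactly \eqref{eq:ghd}.

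Let $\M$ be the set of finite measures $\mu=\frac1{2\pi}n(y,k)\,dy\,dk$ on
$\R\times I$ with $0\le n\le1$. For $\mu\in\M$ we put
$m(y,k)=\frac1{2\pi}\int_{-\infty}^yn(y',k)\,dy'$ and consider the system
\begin{equation}\label{eq:fix}
M(t,x,k)=m\big(Y(t,x,k),k\big),\qquad
Y(t,x,\cdot)=x-tE'+\varphi\big(M(t,x,\cdot)-\tfrac12m(\infty,\cdot)\big).
\end{equation}
This way of integrating the equation is due to \cite{DSY,HD}. We include a
proof, since we need it for both signs of $\varphi$.

\begin{thm}\label{thm:pde}
For each $\mu\in\M$ and $(t,x)\in\R^2$, the system \eqref{eq:fix} has a unique
solution $M(t,x,\cdot)\in L^1(I)$. The function $f=\pa_xM$ solves
\eqref{eq:ghd}, and it is the only solution with initial profile $f(0)$. The map
$\mu\mapsto f(0)$ is a bijection from $\M$ onto the admissible profiles.
\end{thm}

\begin{proof}
\step{Existence} The function $m(\cdot,k)$ is $\frac1{2\pi}$-Lipschitz. By Lemma
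\ref{lem:kappa}, \eqref{eq:fix} is a contraction in $L^1(I)$, and its fixed
point is Lipschitz in $(t,x)$ with values in $L^1(I)$. As $\varphi$ is bounded,
$Y$ and $M$ are Lipschitz in $(t,x)$ uniformly in $k$.

For $x<x'$, the difference quotient $g=(M(t,x',\cdot)-M(t,x,\cdot))/(x'-x)$
satisfies $2\pi g=\bar n\sigma_g$ for some function $0\le\bar n\le1$. So Lemma
\ref{lem:pos} applies. It shows that $f$ is admissible and that
$\pa_xY=\sigma_f\ge c$. Thus $(t,x)\mapsto(t,Y)$ is bi-Lipschitz for each $k$,
and the chain rule gives
\begin{equation}\label{eq:chain}
2\pi f=n(Y,k)\,\sigma_f,\qquad 2\pi j=n(Y,k)\,(E'+\varphi j).
\end{equation}
This proves (ii). Also $M(t,\infty,k)=m(\infty,k)$, which completes (i).

\step{Initial data} Given an admissible profile, define $M(0)$ by integration
and $Y(0)$ by \eqref{eq:fix}, with $M(0,\infty,\cdot)$ in place of
$m(\infty,\cdot)$. By Lemma \ref{lem:pos}, $Y(0,\cdot,k)$ is an increasing
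bi-Lipschitz map. The first identity in \eqref{eq:chain} then determines exactly
one $\mu\in\M$.

\step{Uniqueness} For any solution define $Y(t)$ in the same way. Then
$\pa_xY=\sigma_f\ge c$ and $\pa_tY=-E'-\varphi j$, so (ii) reads
$\pa_tM\,\pa_xY=\pa_xM\,\pa_tY$. In the coordinates $(t,Y)$ this says that $M$
does not depend on $t$. Hence \eqref{eq:fix} holds at all times with the measure
$\mu$ of the initial profile.
\end{proof}

\section{The scattering relation}\label{sec:scatt}

The space of $N$ magnons is $\ell^2(W_N)$, where
$W_N=\{\bx\in\Z^N:x_1<\dots<x_N\}$. For $k\in I'^N$, Bethe's function is
\[
\psi_k(\bx)=\sum_{P\in S_N}\sgn(P)\exp\Big(i\sum_jk_{Pj}x_j
-\frac i2\sum_{j<l}\theta(k_{Pj},k_{Pl})\Big).
\]
It satisfies the contact condition
$\psi(\dots,x,x,\dots)+\psi(\dots,x+1,x+1,\dots)=2\Delta\psi(\dots,x,x+1,\dots)$,
and therefore $H\psi_k=\sum_jE(k_j)\psi_k$ pointwise on $W_N$.

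Let $L_a^2(I'^N)$ denote the antisymmetric square integrable functions. We
define the \emph{Bethe transform} by
$\B_N\Phi=(N!(2\pi)^N)^{-1/2}\int\Phi(k)\psi_k\,dk$. For any $G\in L^2(I'^N)$
and $\bx\in\Z^N$ we also put
\[
\F_tG(\bx)=\frac1{(2\pi)^{N/2}}\int G(k)e^{ik\cdot\bx+i\Theta_t(k)}\,dk,\qquad
\Theta_t(k)=-\frac12\sum_{j<l}\theta(k_j,k_l)-Lt\sum_jE(k_j).
\]
Then, for antisymmetric $\Phi$,
\begin{equation}\label{eq:evol}
e^{-iLtH}\B_N\Phi=\sqrt{N!}\;\F_t\Phi\qquad\text{on }W_N.
\end{equation}
The next fact is a small part of the Plancherel theory of the chain \cite{BG}.

\begin{lem}\label{lem:iso}
The map $\B_N:L^2_a(I'^N)\to\ell^2(W_N)$ is an isometry.
\end{lem}

\begin{proof}
By Parseval's identity $\F_t$ is an isometry into $\ell^2(\Z^N)$, so $\B_N$ is
bounded. By density we may take $\Phi$ smooth and compactly supported in the
open set where the velocities $E'(k_j)$ are distinct. Split $\Phi$ into $N!$
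smooth pieces according to the order of the velocities. Each piece has squared
norm $\|\Phi\|^2/N!$.

Fix $L$ and let $t\to\infty$. By non-stationary phase, the image of a piece
under $\F_t$ concentrates where $\bx/(Lt)$ is near the set of its velocity
vectors. This region lies inside $W_N$ for the increasing order, and outside
$W_N$ for all the others. So the norm of \eqref{eq:evol} tends to $\|\Phi\|$.
That norm does not depend on $t$.
\end{proof}

\begin{defn}
The \emph{string-free subspace} with momenta in $I$ is
$\mathcal H_I^N=\B_N\big(L^2_a(I^N)\big)$.
\end{defn}

It is invariant under the dynamics. As the last proof shows, it consists of the
states which eventually separate into $N$ single magnons with momenta in $I$.

From now on $N\le C_0L$ with $C_0$ fixed, and $L$ is large. Constants may depend
on $\Delta$, $I$, $C_0$ and $t$, but not on $L$ or $N$.

\subsection{Formal derivation of the scattering relation}

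Suppose that $G$ is a product of wave packets, the $j$-th of which is
concentrated near the momentum $\alpha_j$ and oscillates like $e^{-iLy_jk_j}$.
Write $z=((y_j,\alpha_j))_{j\le N}$. For $\bx\in W_N$, the phase in
$\F_tG(\bx)$ is stationary when all the quantities
\begin{equation}\label{eq:d}
d_j(\bx,z)=\frac{x_j}L+\frac1{2L}\sum_{l}\varphi(\alpha_j,\alpha_l)\sgn(j-l)
-tE'(\alpha_j)-y_j
\end{equation}
vanish. This is the analogue of the relation found in \cite{DH}. If the
right-hand side is increasing as a function of the position, then the continuum
version of $d_j=0$ is \eqref{eq:fix}.

Two points need justification. First, the factor $\sqrt{N!}$ in \eqref{eq:evol}
could amplify the non-stationary contributions. Second, for $\Delta<0$ the
monotonicity is not given, and it must be proved.

\subsection{Rigorous derivation of the scattering relation}

Fix a real $\chi\in C_c^\infty(-1,1)$ with $\|\chi\|_{L^2}=1$, and set
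\[
g_{y,\alpha}(k)=L^{1/4}\chi\big(\sqrt L(k-\alpha)\big)e^{-iLyk},\qquad
g_z=\bigotimes_jg_{y_j,\alpha_j},\qquad dz=\prod_j\frac{L\,dy_j\,d\alpha_j}{2\pi}.
\]
We have $\int|g_z\rangle\langle g_z|\,dz=1$. A unit vector
$\Phi\in L^2_a(I^N)$ therefore defines a symmetric probability measure
$P_\Phi(dz)=|\langle g_z,\Phi\rangle|^2dz$. It is carried by the set $\Gamma$
where all $\alpha_j$ are within $L^{-1/2}$ of $I$. For measurable
$\Zs\subset\Gamma$ let
\begin{equation}\label{eq:T}
T_\Zs=\int_\Zs|g_z\rangle\langle g_z|\,dz,\qquad\text{so that}\qquad
0\le T_\Zs\le1,\qquad
\|T_\Zs\Phi\|^2\le\langle\Phi,T_\Zs\Phi\rangle=P_\Phi(\Zs).
\end{equation}
The function $T_\Zs\Phi$ is supported in $I'^N$. It is antisymmetric under every
permutation which preserves $\Zs$.

\begin{defn}
A pair $(\bx,z)\in W_N\times\Gamma$ is \emph{$\delta$-compatible} if
$|d_j(\bx,z)|\ge\delta$ for fewer than $\delta L$ indices $j$.
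\end{defn}

\begin{prop}\label{prop:phase}
Let $\delta>0$ and $t\in\R$. For $L$ large enough the following holds. If
$\X\subset W_N$, $\Zs\subset\Gamma$, and no pair in $\X\times\Zs$ is
$\delta$-compatible, then
\[
\big\|\one_\X\sqrt{N!}\,\F_tT_\Zs\Phi\big\|\le L^{-L}\|\Phi\|
\qquad\text{for all }\Phi\in L^2(I^N).
\]
\end{prop}

\begin{proof}
\step{Pointwise bound} Note that $d=(\bx+\nabla\Theta_t(\alpha))/L-y$. The
substitution $k=\alpha+u/\sqrt L$ gives
\[
|\F_tg_z(\bx)|\le\Big|\int\prod_j\chi(u_j)\,e^{i\Omega(u)}\,
e^{i\sqrt L\,u\cdot d}\,du\Big|,
\]
where
$\Omega(u)=\Theta_t(\alpha+u/\sqrt L)-\Theta_t(\alpha)
-\nabla\Theta_t(\alpha)\cdot u/\sqrt L$.
For large $L$, the function $\Omega$ is holomorphic on the polydisc
$|u_j|\le2$. There each of the pair terms of $\Theta_t$ contributes $O(1/L)$ to
$\Omega$, and each of the one-body terms contributes $O(1)$. Hence
$|\Omega|\le CN$. Cauchy's estimates give
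$|\pa^\beta e^{i\Omega}|\le\beta!\,e^{CN}$ on $[-1,1]^N$ for every multi-index
$\beta$.

Let $\nu\ge1$ be an integer. We integrate by parts with the operator
$\prod_j(1-\pa_{u_j}^2)^\nu$, which has order $2\nu$ in each variable. By the
Leibniz rule,
\[
|\F_tg_z(\bx)|\le C_\nu^N\prod_j(1+Ld_j^2)^{-\nu}.
\]
If the pair is not $\delta$-compatible, it follows that
\[
|\F_tg_z(\bx)|\le C_\nu^N(\delta^2L)^{-(\nu-1)\delta L}\prod_j(1+Ld_j^2)^{-1}.
\]

\step{Schur test} The sum of the last product over $\bx\in\Z^N$ is at most
$(C\sqrt L)^N$. So is its integral over $z\in\Gamma$, as one sees by integrating
in $y$ first. Now
$\F_tT_\Zs\Phi=\int_\Zs\F_tg_z\,\langle g_z,\Phi\rangle\,dz$, and
$z\mapsto\langle g_z,\Phi\rangle$ has norm $\|\Phi\|$ in $L^2(dz)$. Since
$\sqrt{N!}\le(C_0L)^{N/2}$, the Schur test bounds the left-hand side of the
claim by
\[
C_\nu^L\,L^{C_0L}\,(\delta^2L)^{-(\nu-1)\delta L}\,\|\Phi\| ,
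\]
with a new constant $C_\nu$. It remains to choose $\nu$ with
$(\nu-1)\delta\ge C_0+2$.
\end{proof}

We next show that compatible pairs are macroscopically unique. Let
$\mu_z=\frac1L\sum_j\delta_{(y_j,\alpha_j)}$. We denote by $\dist$ the bounded
Lipschitz distance, which metrizes the weak convergence of finite measures on
$\R\times I'$.

\begin{prop}\label{prop:rigid}
Let $\mu\in\M$ and let $M$ solve \eqref{eq:fix}. Let $t,x\in\R$, $q\in C(I')$
and $\e>0$. There is $\delta>0$ such that, for $L\ge1/\delta$, every
$\delta$-compatible pair with $\dist(\mu_z,\mu)\le\delta$ satisfies
\[
\Big|\frac1L\sum_{j:\,x_j\le Lx}q(\alpha_j)-\int_Iq(k)M(t,x,k)\,dk\Big|\le\e .
\]
\end{prop}

\begin{proof}
Consider any sequence of such pairs with $\delta\to0$, and put
$F_L=\frac1L\sum_j\delta_{(x_j/L,\alpha_j)}$. It suffices to show that $F_L$
converges weakly to $\pa_xM(t,x,k)\,dx\,dk$.

\step{Compactness} By \eqref{eq:d}, $|x_j/L-y_j|\le C$ for all but $o(L)$
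indices. So the measures $F_L$ are tight. Let $F$ be a limit point. It is
carried by $\R\times I$. Its first marginal is bounded by the Lebesgue measure,
because the $x_j$ are distinct integers. Define
\[
Y_F(x,k)=x-tE'(k)+\frac12\int\varphi(k,k')\sgn(x-x')\,F(dx',dk').
\]
This function is continuous, and Lipschitz in $x$. The first marginal of $F$ has
no atoms, so $Y_{F_L}\to Y_F$ locally uniformly along the subsequence. Since
$Y_{F_L}(x_j/L,\alpha_j)=y_j+d_j$, the map $(x,k)\mapsto(Y_F(x,k),k)$ pushes $F$
forward to $\mu$.

\step{Exclusion} In particular $F$ and $\mu$ have the same second marginal, and
we may disintegrate $F=F_k(dx)\,dk$. For a.e.\ $k$, the map $Y_F(\cdot,k)$
pushes $F_k$ forward to $\frac1{2\pi}n(y,k)\,dy$. As $n\le1$, every interval $J$
satisfies
\[
2\pi F_k(J)\le|Y_F(J,k)|\le\int_J|\pa_xY_F(x,k)|\,dx .
\]
So $F$ has a bounded density $\tilde f\ge0$. Moreover
$\pa_xY_F=\sigma_{\tilde f}$ and $2\pi\tilde f\le|\sigma_{\tilde f}|$. This is
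\eqref{eq:weakpauli} for $g=\tilde f(x,\cdot)$ and a.e.\ $x$. By Lemma
\ref{lem:pos}, $\pa_xY_F\ge c$.

\step{Identification} Since $Y_F(\cdot,k)$ is strictly increasing, the function
$\tilde M(x,k)=F_k((-\infty,x])$ equals $m(Y_F(x,k),k)$, and
$\tilde M(\infty,k)=m(\infty,k)$. Thus $\tilde M$ solves \eqref{eq:fix}, and
$\tilde M=M(t)$ by Theorem \ref{thm:pde}.
\end{proof}

\section{Hydrodynamic limit via the Bethe transform}\label{sec:limit}

\subsection{Local conserved quantities}

We use the following standard facts \cite{Lu,KBI}. There are operators
$Q_0,Q_1,Q_2,\dots$, where $Q_0$ is the number of magnons, $Q_1=H$, and the
others are higher logarithmic derivatives of the transfer matrix. Each $Q_r$ is
the sum of the translates of a self-adjoint term of finite range. This term
conserves the number of magnons and vanishes when there is no magnon in its
support. With a suitable normalization,
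\begin{equation}\label{eq:charges}
Q_r\psi_k=\sum_jq_r(k_j)\,\psi_k,\qquad q_0=1,\qquad
q_r=(E\,\pa_k)^{r-1}E\quad(r\ge1).
\end{equation}
The references state \eqref{eq:charges} on a ring, for solutions of the Bethe
equations. For fixed $N$ these solutions become dense in $I'^N$ as the ring
grows. At a given $\bx$ the identity involves only finitely many sites, so it
holds on $\Z$ for all $k\in I'^N$. Consequently $\B_N$ intertwines $Q_r$ with
multiplication by $\sum_jq_r(k_j)$.

We write $Q_r^{\le a}$ for the sum of the terms of $Q_r$ supported in
$(-\infty,a]$.

\begin{lem}\label{lem:complete}
If $g\in L^1(I)$ and $\int_Iq_rg\,dk=0$ for all $r\ge1$, then $g=0$.
\end{lem}

\begin{proof}
In the variable $\lambda$, the function $q_r$ is a nonzero multiple of the
derivative $a_1^{(r-1)}$. Let $G$ be the density of $g\,dk$ in this variable.
All derivatives of the real analytic function $a_1*G$ vanish at the origin, so
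$a_1*G=0$. Since $\hat a_1$ has no zeros, $G=0$.
\end{proof}

We also need Araki's theorem \cite{Ar}. Let $Q$ be a translation invariant
finite range Hamiltonian on a spin chain, let $Q_\Lambda$ be its restriction to
a finite interval, and let $B$ be a local operator. Then
$\|e^{\tau Q_\Lambda}Be^{-\tau Q_\Lambda}\|$ is bounded uniformly in $\Lambda$,
and locally uniformly in $\tau\in\mathbb C$. On $\ell^2(W_p)$ the operators
$Q_r$ are bounded, and they are strong limits of their restrictions. By
Gronwall's inequality we obtain
\begin{equation}\label{eq:araki}
\big\|e^{\tau(Q_r-B)}e^{-\tau Q_r}\big\|_{\ell^2(W_p)\to\ell^2(W_p)}\le C(\tau),
\qquad\tau\in\R,
\end{equation}
where $B$ is the sum of the terms of $Q_r$ which straddle a given bond. The
constant does not depend on $p$ or on the bond.

\begin{prop}\label{prop:charge}
Let $\mu\in\M$, $t,x\in\R$, $r\ge0$ and $\e>0$, and let
$h=\int_Iq_r(k)M(t,x,k)\,dk$. There is $\delta>0$ such that, with
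$\Zs=\{z\in\Gamma:\dist(\mu_z,\mu)\le\delta\}$,
\[
\Big\|\one_{\{|Q_r^{\le Lx}-Lh|>3\e L\}}\;e^{-iLtH}\B_NT_\Zs\Phi\Big\|
\longrightarrow0\qquad\text{as }L\to\infty,
\]
uniformly in $N\le C_0L$ and in the unit vector $\Phi\in L^2_a(I^N)$.
\end{prop}

\begin{proof}
Take $\delta$ from Proposition \ref{prop:rigid} with $q=q_r$. Write $Q=Q_r$,
$a=Lx$ and $\Psi=e^{-iLtH}\B_NT_\Zs\Phi$. For $0\le p\le N$ let $\X_p$ be the
set of configurations with exactly $p$ magnons in $(-\infty,a]$. The projections
$\one_{\X_p}$ commute with $Q^{\le a}$. So it is enough to prove an
exponentially small bound for each $p$.

\step{Reduction to two blocks} Let
\[
\Zs_p=\Big\{z\in\Zs:\Big|\sum_{j\le p}q_r(\alpha_j)-Lh\Big|\le\e L\Big\},
\qquad G=T_{\Zs_p}\Phi .
\]
By Proposition \ref{prop:rigid}, no pair in $\X_p\times(\Zs\setminus\Zs_p)$ is
$\delta$-compatible. Then \eqref{eq:evol} and Proposition \ref{prop:phase} give
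\[
\big\|\one_{\X_p}\Psi-\one_{\X_p}\sqrt{N!}\,\F_tG\big\|\le L^{-L}.
\]
The function $G$ has norm at most one. It is antisymmetric in the first $p$
variables and in the last $N-p$ variables. For large $L$ it is supported where
$|\sum_{j\le p}q_r(k_j)-Lh|\le2\e L$. The function
\[
\omega(k)=\exp\Big(-\frac i2\sum_{j\le p<l}\theta(k_j,k_l)-iLt\sum_jE(k_j)\Big)
\]
has modulus one and is symmetric within each of the two blocks. On
$W_p\times W_{N-p}$ we therefore have
\[
\sqrt{N!}\,\F_tG=\Xi:=\binom Np^{1/2}(\B_p\otimes\B_{N-p})(\omega G).
\]
By Lemma \ref{lem:iso}, $\|\Xi\|\le2^{N/2}$. By \eqref{eq:charges}, $\Xi$ lies
in the spectral subspace of $Q\otimes1$ for the interval
$[L(h-2\e),L(h+2\e)]$.

\step{Removal of the boundary terms} We have
$\one_{\X_p}\Xi=(\Pi_-\otimes\Pi_+)\Xi$, where $\Pi_-$ projects on the
configurations contained in $(-\infty,a]$ and $\Pi_+$ on those contained in
$(a,\infty)$. The operator $Q^{\le a}$ acts on the first factor. Let $B$ be the
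sum of the terms of $Q$ which straddle the cut. Then $Q-B$ commutes with $\Pi_-$
and agrees with $Q^{\le a}$ on its range. Hence
$e^{\tau Q^{\le a}}\Pi_-=\Pi_-e^{\tau(Q-B)}$, and \eqref{eq:araki} yields
\[
\big\|e^{\tau(Q^{\le a}-Lh)}\one_{\X_p}\Xi\big\|
\le C(\tau)\,2^{N/2}e^{2|\tau|\e L}.
\]
We use this with $\tau=\pm(C_0+1)/\e$. It shows that the component of
$\one_{\X_p}\Xi$ on which $|Q^{\le a}-Lh|>3\e L$ has norm at most $Ce^{-L}$.
\end{proof}

\subsection{The Euler limit}

The last ingredient is the Pauli principle for the measures $\mu_z$.

\begin{lem}\label{lem:pauli}
For every bounded rectangle $D\subset\R^2$, every $\e>0$ and every unit vector
$\Phi\in L^2_a(I^N)$,
\[
P_\Phi\Big(\mu_z(D)\ge\frac{|D|}{2\pi}+\e\Big)\le\frac{N}{\e^2L^2}.
\]
\end{lem}

\begin{proof}
Let $T=\frac L{2\pi}\int_D|g_{y,\alpha}\rangle\langle g_{y,\alpha}|\,dy\,d\alpha$.
Then $0\le T\le1$ and $\tr T=L|D|/2\pi$. On $L^2_a(\R^N)$ the operator
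$K=\sum_jT_j$ satisfies $0\le K\le\tr T$. Let $V$ be the isometry
$\Phi\mapsto\langle g_z,\Phi\rangle$, and let $A$ be multiplication by
$L\mu_z(D)$. We have $V^*AV=K$ and $V^*A^2V=K^2+\sum_j(T_j-T_j^2)$. Hence
$\|AV-VK\|^2\le N$. With $\Pi=\one_{\{A\ge\tr T+\e L\}}$ we can write
\[
\Pi V=\int_0^\infty e^{-\tau A}\,\Pi\,(AV-VK)\,e^{\tau K}\,d\tau ,
\]
so that $\|\Pi V\|\le\sqrt N/(\e L)$.
\end{proof}

\begin{defn}
Let $\Psi_L$ be unit vectors and let $0\le f\in L^1(\R\times I)$. We say that
$\Psi_L$ \emph{has profile} $f$ if, for all $r\ge0$, $x\in\R$ and $\e>0$,
\[
\big\|\one_{\{|L^{-1}Q_r^{\le Lx}-h_r(x)|>\e\}}\Psi_L\big\|\longrightarrow0,
\qquad h_r(x)=\int_{-\infty}^x\int_Iq_r(k)f(x',k)\,dk\,dx'.
\]
\end{defn}

This is a law of large numbers for the magnetization, the energy and the higher
conserved densities. We can now state our main result.

\begin{thm}\label{thm:main}
Let $\Delta$ and $I$ be as in Definition \ref{def:I}.
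\begin{itemize}
\item[(i)] Let $\Psi_L\in\mathcal H_I^{N_L}$ be unit vectors with profile $f_0$,
and assume that $N_L/L\to\int f_0$. Then $f_0$ is admissible. For every
$t\in\R$, the vectors $e^{-iLtH}\Psi_L$ have profile $f(t)$, where $f$ is the
unique solution of \eqref{eq:ghd} with $f(0)=f_0$.
\item[(ii)] For every admissible profile $f_0$ there are vectors $\Psi_L$ as in
(i).
\end{itemize}
\end{thm}

\begin{proof}
Write $\Psi_L=\B\Phi_L$, where $\B=\B_{N_L}$, and let $P_L=P_{\Phi_L}$. By Lemma
\ref{lem:iso} and \eqref{eq:T}, every symmetric set $\Zs\subset\Gamma$ satisfies
\begin{equation}\label{eq:pairing}
P_L(\Zs)=\langle\Psi_L,\B T_\Zs\Phi_L\rangle,\qquad
\|\Psi_L-\B T_\Zs\Phi_L\|^2\le1-P_L(\Zs).
\end{equation}
The second relation and Proposition \ref{prop:charge} have the following
consequence.
\begin{itemize}
\item[$(*)$] If $\mu_z$ converges in $P_L$-probability to some $\mu\in\M$, then
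for every $t$ the vectors $e^{-iLtH}\Psi_L$ have profile $\pa_xM(t)$, with $M$
given by \eqref{eq:fix}.
\end{itemize}
We verify the hypothesis of $(*)$ in the situation of (i).

\step{Tightness} Let $0<\e<1$. Let $\X$ be the set of configurations with at
most $\e L$ magnons outside $[-\ell L,\ell L]$. By the assumptions on $Q_0$ and
$N_L$, we can fix $\ell$ so that $\|\one_{\X^c}\Psi_L\|\to0$. Let $\Zs$ be the
set where $|y_j|>\ell+1+C_0\|\varphi\|_\infty$ for at least $2\e L$ indices. At
time $t=0$, every pair in $\X\times\Zs$ has $|d_j|\ge1$ for at least $\e L$
indices. By \eqref{eq:pairing} and Proposition \ref{prop:phase},
\[
P_L(\Zs)\le\|\one_{\X^c}\Psi_L\|+L^{-L}\longrightarrow0 .
\]
Hence the laws of $\mu_z$ under $P_L$ are tight. Let $\mathcal P$ be a limit
point. Lemma \ref{lem:pauli}, applied to the open rectangles with rational
corners, shows that $\mathcal P$ is carried by $\M$.

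\step{Identification of the initial measure} Suppose that $\mu\in\M$ has an
initial profile different from $f_0$. By Lemma \ref{lem:complete} there are $r$
and $x$ for which the two profiles give different values of $h_r(x)$. Apply
Proposition \ref{prop:charge} at $t=0$, with $\e$ equal to one eighth of the
difference. Up to vectors whose norm tends to zero, $\Psi_L$ and
$\B T_\Zs\Phi_L$ then lie in orthogonal spectral subspaces of $Q_r^{\le Lx}$. By
\eqref{eq:pairing}, $P_L(\dist(\mu_z,\mu)\le\delta)\to0$. So $\mu$ is not in the
support of $\mathcal P$.

It follows that $f_0$ is the initial profile of some $\mu\in\M$, and in
particular it is admissible. By Theorem \ref{thm:pde} this $\mu$ is unique.
Every limit point $\mathcal P$ is thus the Dirac mass at $\mu$, and $(*)$ proves
(i).

\step{Construction of initial states} Let $\mu\in\M$ correspond to a given
admissible $f_0$. Divide $I$ into $\lfloor\sqrt L\rfloor$ intervals $I_a$ of
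equal length $\rho$, with midpoints $k_a$. The functions
\[
e_{a,b}(k)=\rho^{-1/2}\,\one_{I_a}(k)\,e^{-2\pi ibk/\rho},\qquad b\in\Z,
\]
are orthonormal. We attach to $e_{a,b}$ the point $(2\pi b/(\rho L),k_a)$. These
points form a grid with cells of area $2\pi/L$. Since $n\le1$, we can select a
finite set $S_L$ of them such that $\frac1L\sum_{\zeta\in S_L}\delta_\zeta$
converges weakly to $\mu$. Let $\Phi_L$ be the Slater determinant of the
selected functions, and let $N_L=|S_L|$.

Consider the probability measure
$\frac L{2\pi}|\langle g_{y,\alpha},e_{a,b}\rangle|^2dy\,d\alpha$. After we
center it at its grid point and dilate it by $\sqrt L$, it depends only on
$\rho\sqrt L$, which tends to $|I|$. So these measures concentrate uniformly at
their grid points, and the mean of $\mu_z$ converges weakly to $\mu$. Moreover
$P_L$ is a determinantal measure with a projection kernel. Hence the variance of
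$\int\phi\,d\mu_z$ is at most $N_L\|\phi\|_\infty^2/L^2$ for every bounded
$\phi$. Thus $\mu_z\to\mu$ in probability, and $(*)$ proves (ii).
\end{proof}

\begin{remark}
Propositions \ref{prop:phase} and \ref{prop:charge} and Lemma \ref{lem:pauli}
are bounds on operator norms. They remain true after tensoring with an auxiliary
Hilbert space. By purification, Theorem \ref{thm:main}(i) therefore holds for
density matrices supported in $\mathcal H_I^{N_L}$.
\end{remark}

\begin{remark}
Since $\|Q_r^{\le a}\|\le CN$, expectations converge as well. The operator
$J_r(a)=-i[H,Q_r^{\le a}]$ is the current of $Q_r$ through the cut at $a$.
Integrating the Heisenberg equation, we find
\[
\int_0^t\big\langle e^{-iL\tau H}\Psi_L,\,J_r(Lx)\,e^{-iL\tau H}\Psi_L\big\rangle\,d\tau
\longrightarrow\int_Iq_r(k)\big(M(0,x,k)-M(t,x,k)\big)\,dk .
\]
For a.e.\ $x$ the limit equals $\int_0^t\int_Iq_r\,vf\,dk\,d\tau$. So the
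formula for the currents used in \cite{BCDF} is here a consequence of the
dynamics.
\end{remark}

\section{An example: zero temperature}\label{sec:ex}

Let $I=[-k_0,k_0]$, and let $k_F:\R\to[0,k_0]$ be measurable with compact
support. For each $x$, Lemma \ref{lem:kappa} gives a unique solution of
\[
2\pi f_0(x,k)=\one_{\{|k|\le k_F(x)\}}\,\big(1+\varphi f_0(x,\cdot)\big)(k).
\]
This is the equation for the density of Bethe roots in the ground state of the
chain at fixed magnetization, with Fermi momentum $k_F(x)$ \cite{YY,Ko}. By
Lemma \ref{lem:pos} the profile $f_0$ is admissible.

Theorem \ref{thm:main}(ii) then provides states whose magnetization, energy and
higher conserved densities are, at each macroscopic point, those of the
corresponding ground state. By part (i), every string-free sequence with this
property and with $N_L/L\to\int f_0$ follows \eqref{eq:ghd} forever. A piecewise
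constant $k_F$ describes the junction of segments with different magnetizations.

In this example $n$ takes only the values $0$ and $1$. By \eqref{eq:chain},
\[
2\pi f(t,x,k)\in\big\{0,\ \sigma_{f(t,x,\cdot)}(k)\big\}
\qquad\text{for all $t$ and a.e.\ }(x,k).
\]
So the local state always consists of completely filled and completely empty
sets of momenta, and no entropy is produced, even after the Fermi contour folds.
This is the zero entropy hydrodynamics described in \cite{DDKY} for the Bose
gas.

\paragraph{Concluding remarks.}
We have proved the Euler scale limit of the XXZ chain on the string-free
subspaces $\mathcal H_I^N$, for every anisotropy and all times. The Bethe ansatz
enters through an explicit isometry and the local charges. Completeness of the
Bethe states and the string hypothesis are not used.

The general case remains open. When strings are present, the terms of the Bethe
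function in which two strings are interleaved no longer have modulus one, and
the proof of Proposition \ref{prop:phase} does not apply to them. For the same
reason we do not cover states which are only approximately string-free, such as
one expects the exact ground state in a slowly varying magnetic field to be. For
$|\Delta|<1$ we also do not cover states which populate both arcs
$\{\cos k>\Delta\}$ and $\{\cos k<\Delta\}$ at once.

\begin{thebibliography}{99}\small
\bibitem{AN} A. Aggarwal, M. Nicoletti, Hydrodynamic limit of the Toda lattice,
arXiv:2611.23805 (2026).
\bibitem{Ar} H. Araki, Gibbs states of a one dimensional quantum lattice,
\emph{Comm. Math. Phys.} 14 (1969), 120--157.
\bibitem{BG} D. Babbitt, E. Gutkin, The Plancherel formula for the infinite XXZ
Heisenberg spin chain, \emph{Lett. Math. Phys.} 20 (1990), 91--99.
\bibitem{BCDF} B. Bertini, M. Collura, J. De Nardis, M. Fagotti, Transport in
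out-of-equilibrium XXZ chains: exact profiles of charges and currents,
\emph{Phys. Rev. Lett.} 117 (2016), 207201.
\bibitem{BDS} C. Boldrighini, R. L. Dobrushin, Yu. M. Sukhov, One-dimensional
hard rod caricature of hydrodynamics, \emph{J. Stat. Phys.} 31 (1983), 577--616.
\bibitem{BPP} M. Borsi, B. Pozsgay, L. Pristy\'ak, Current operators in Bethe
ansatz and generalized hydrodynamics: an exact quantum-classical correspondence,
\emph{Phys. Rev. X} 10 (2020), 011054.
\bibitem{BE} V. B. Bulchandani, F. H. L. Essler, Microscopically exact transport
equation for the quantum Calogero model, arXiv:2609.03018 (2026).
\bibitem{CDY} O. A. Castro-Alvaredo, B. Doyon, T. Yoshimura, Emergent
hydrodynamics in integrable quantum systems out of equilibrium,
\emph{Phys. Rev. X} 6 (2016), 041065.
\bibitem{CS} D. A. Croydon, M. Sasada, Generalized hydrodynamic limit for the
box-ball system, \emph{Comm. Math. Phys.} 383 (2021), 427--463.
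\bibitem{DDKY} B. Doyon, J. Dubail, R. Konik, T. Yoshimura, Large-scale
description of interacting one-dimensional Bose gases: generalized hydrodynamics
supersedes conventional hydrodynamics, \emph{Phys. Rev. Lett.} 119 (2017),
195301.
\bibitem{DH} B. Doyon, F. H\"ubner, Towards an ab initio derivation of
generalised hydrodynamics from a gas of interacting wave packets,
arXiv:2307.09307 (revised 2025).
\bibitem{DSY} B. Doyon, H. Spohn, T. Yoshimura, A geometric viewpoint on
generalized hydrodynamics, \emph{Nucl. Phys. B} 926 (2018), 570--583.
\bibitem{DGK} M. Dugave, F. G\"ohmann, K. K. Kozlowski, Functions characterizing
the ground state of the XXZ spin-1/2 chain in the thermodynamic limit,
\emph{SIGMA} 10 (2014), 043.
\bibitem{HD} F. H\"ubner, B. Doyon, Existence and uniqueness of solutions to the
generalized hydrodynamics equation, preprint (2024).
\bibitem{KBI} V. E. Korepin, N. M. Bogoliubov, A. G. Izergin, \emph{Quantum
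Inverse Scattering Method and Correlation Functions}, Cambridge University
Press, 1993.
\bibitem{Ko} K. K. Kozlowski, On condensation properties of Bethe roots
associated with the XXZ chain, \emph{Comm. Math. Phys.} 357 (2018), 1009--1069.
\bibitem{Lu} M. L\"uscher, Dynamical charges in the quantized renormalized
massive Thirring model, \emph{Nucl. Phys. B} 117 (1976), 475--492.
\bibitem{NY} B. Nachtergaele, H.-T. Yau, Derivation of the Euler equations from
quantum dynamics, \emph{Comm. Math. Phys.} 243 (2003), 485--540.
\bibitem{OVY} S. Olla, S. R. S. Varadhan, H.-T. Yau, Hydrodynamical limit for a
Hamiltonian system with weak noise, \emph{Comm. Math. Phys.} 155 (1993),
523--560.
\bibitem{SBDD} M. Schemmer, I. Bouchoule, B. Doyon, J. Dubail, Generalized
hydrodynamics on an atom chip, \emph{Phys. Rev. Lett.} 122 (2019), 090601.
\bibitem{Tak} M. Takahashi, \emph{Thermodynamics of One-Dimensional Solvable
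Models}, Cambridge University Press, 1999.
\bibitem{YY} C. N. Yang, C. P. Yang, One-dimensional chain of anisotropic
spin-spin interactions I, II, \emph{Phys. Rev.} 150 (1966), 321--339.
\end{thebibliography}

\end{document}
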